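\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{teo}{Theorem}[section]
\newtheorem{defi}{Definition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{prop}{Proposition}[section]
\newcommand{\db}{\overline{\partial}}
\newcommand{\Dd}{\overline{\eth}}
\newcommand{\X}{\mathcal X}
\newcommand{\W}{\mathcal W}
\newcommand{\G}{\mathcal G}
\newcommand{\PP}{\mathcal P}
\newcommand{\C}{\mathbb C}
\newcommand{\wto}{\rightharpoonup}
\DeclareMathOperator{\Res}{Res}

\title{\bf Degenerating complex manifolds, spectral convergence of the $L^2$-$\db$-complex and limit $K$-homology classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $X_t$ be a one-parameter degeneration of compact complex manifolds of dimension $m$, with the metrics induced by a Hermitian metric on the total space. Let $F$ be a Hermitian holomorphic vector bundle on the total space. With no assumption on the central fibre $X_0$, we prove that the Dirac-Dolbeault operator on $F$-valued $(m,\bullet)$-forms converges in the norm resolvent sense as $t\to0$, and we determine the limit. In general it is not the $L^2$-operator of $X_0$. It is a direct sum of $L^2$-operators on subvarieties of $X_0$, with coefficients in Hodge bundles. We also show that every nonzero eigenvalue is asymptotic to $c|t|^{2a}|\log|t||^{b}$, with $a$ rational and $b$ an integer. For projective families, the limit operator represents the Baum-Fulton-MacPherson class of any flat limit of $K_{X_t}\otimes F$.
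\end{abstract}

\tableofcontents

\section*{Introduction}

Let $(\X,\gamma)$ be a Hermitian complex space of pure dimension $m+1\geq2$, and let $p:\X\to\mathbb D$ be a proper holomorphic map onto a disc, with fibres $X_t$. We call $p$ a \emph{degeneration} if $\X\setminus X_0$ is dense and smooth and $p$ is a submersion there. The central fibre may be reducible, non-reduced and singular in any dimension. Let $F\to\X$ be a holomorphic vector bundle with a smooth Hermitian metric. For $t\neq0$ let $\Dd_t=\db+\db^*$ act on the $F$-valued $(m,\bullet)$-forms of $(X_t,\gamma)$, and let $\lambda^q_1(t)\leq\lambda_2^q(t)\leq\dots$ be the eigenvalues of $\Dd_t^2$ in bidegree $(m,q)$. This paper determines what happens to $\Dd_t$ and to its eigenvalues as $t\to0$. By Serre duality this also covers $(0,\bullet)$-forms.

The corresponding question for a fixed manifold with a degenerating metric is studied by Bei in \cite{Bei2} and \cite{Bei1}. In \cite{Bei1} the compact convergence of Kuwae and Shioya \cite{KS} is used to deform the operator of a resolution into the operator $\Dd_{F,m,\mathrm{abs}}$ of the maximal $L^2$-$\db$-complex of a space with isolated singularities. This identifies their $K$-homology classes. The relation between such classes and those of Baum, Fulton and MacPherson \cite{BFM} is the subject of \cite{BP} and \cite{Lott}.

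When the complex structure degenerates, the general results known to us concern functions. Convergence of the spectrum is due to Ji and Wentworth \cite{JW} for curves, and to Yoshikawa \cite{Yo} for projective manifolds. Gromov \cite{Gro} gave lower bounds for the eigenvalues. The order $1/|\log|t||$ of the small eigenvalues was found by Dai and Yoshikawa \cite{DY} for curves, and by Cao \cite{Cao} in higher dimension. For forms there are convergence theorems under a conic model for the metric, see e.g.\ \cite{AT}. There are also asymptotic formulas for the analytic torsion, see \cite{EF} and its references, but these do not control individual eigenvalues.

For forms a new phenomenon appears: infinitely many eigenforms can concentrate along subvarieties of $X_0$. We attach to the degeneration finitely many irreducible subvarieties $Z\subset X_0$, and Nakano semipositive bundles $V_{k,Z}$, $0\leq k\leq m$, on Zariski open subsets $Z^\circ\subset Z$. They are read off from the residues of holomorphic forms on a semistable model. Let $\Dd_0$ be the direct sum of the rolled-up operators of the maximal complexes
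$$L^2\Omega^{\dim Z,\bullet}(Z^\circ,V_{k,Z}\otimes F,\gamma).$$
Our main result, Th.~\ref{main}, says that the resolvent of $\Dd_t$ converges in norm to that of $\Dd_0$, after suitable identifications. In particular
\begin{equation}\label{i1}
\lim_{t\to0}\lambda_j^q(t)=\lambda^q_j(0)\qquad\text{for all }j\text{ and }q,
\end{equation}
where the $\lambda_j^q(0)$ are the eigenvalues of $\Dd_0^2$ in degree $q$. If $\X$ is smooth and $X_0$ is a reduced divisor with simple normal crossings, the limit is the union of the spectra of the components of $X_0$ \emph{and of all their intersections}. Thus, when a quadric surface degenerates to two planes, their common line contributes its whole spectrum. If $X_0$ has rational singularities, the limit is the operator $\Dd_{F,m,\mathrm{abs}}$ of $X_0$. For K\"ahler surfaces, \eqref{i1} gives the convergence of the Hodge spectrum in every degree.

We then determine the rate at which eigenvalues tend to zero. By Th.~\ref{small}, each $\lambda_j^q(t)$ either vanishes for all small $t$ or satisfies
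\begin{equation}\label{i2}
\lambda_j^q(t)\sim c\,|t|^{2a}\,\bigl|\log|t|\bigr|^{b},\qquad c>0,\quad a\in\mathbb Q_{\geq0},\quad b\in\mathbb Z,\quad |b|\leq m.
\end{equation}
For projective families and trivial $F$, all nonzero eigenvalues tending to zero have $(a,b)=(0,-1)$. Finally, Th.~\ref{khom} shows that $[\Dd_0]\in KK_0(C(X_0),\C)$ is the specialization of $[\Dd_t]$. For a projective family with Cohen-Macaulay central fibre, it is the Baum-Fulton-MacPherson class of $\omega_{X_0}\otimes F$.

The paper has three sections. The first collects the $L^2$-estimates, the functional analysis and the residue filtration. This filtration is of the kind studied by Olano \cite{Ola}, and the norms on its graded pieces are close to those in \cite{BoJ} and \cite{CC}. The second section proves the main theorem. Its starting point is a Montel theorem for holomorphic forms on the varying fibres, obtained from the Ohsawa-Takegoshi theorem. From it we derive the splitting of the limit according to supports and the positivity of $V_{k,Z}$. The limit complex is then a resolution, by the method of \cite{PS}, \cite{Rup} and \cite{SZ}. The \v Cech collating formula, see \cite[\S9]{BT}, applied on small balls, reduces forms of higher degree to holomorphic ones. The third section treats small eigenvalues and $K$-homology. That small eigenvalues reflect a spectral sequence is familiar from adiabatic limits \cite{MM}.

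We do not treat the bidegrees $(i,q)$ with $0<i<m$, except where K\"ahler symmetry reduces them to our case. We expect their limit to be described in the same way by the whole weight-graded nearby cycle module.

\section{Background material}

\subsection{Hermitian complex spaces and $L^2$-estimates}

A reduced complex space is Hermitian if its regular part has a metric which, near every point of the space, is induced by a smooth Hermitian metric through an embedding in an open subset of $\C^N$. Smooth functions and forms on such a space are local restrictions of ambient ones.

For a $(d,0)$-form $u$ on a manifold of dimension $d$, we denote by $|u|^2$ the measure $i^{d^2}u\wedge\overline u$. It does not depend on a metric. We write $(d,q)$-forms locally as $\varphi\wedge u$, with $\varphi$ of type $(0,q)$, and put $|\varphi\wedge u|^2=|\varphi|^2|u|^2$. Here $|d\overline z_j|=1$ for the metric $i\sum dz_j\wedge d\overline z_j$. The operator $\db$ always has its maximal domain $\mathcal D(\db)$. We use the following three theorems.

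\begin{prop}[{\cite[Th.~4.1]{Dem}}]\label{horm}
Let $(N,\omega)$ be a K\"ahler manifold of dimension $d$ which admits some complete K\"ahler metric. Let $V$ be a Nakano semipositive bundle, and let $\psi$ be smooth with $i\partial\db\psi\geq c\,\omega$, $c>0$. Then every $\db$-closed $V$-valued $(d,q)$-form $\alpha$, $q\geq1$, with $\int|\alpha|^2e^{-\psi}<\infty$ can be written as $\db\beta$ with
$$\int|\beta|^2e^{-\psi}\leq c^{-1}\int|\alpha|^2e^{-\psi}.$$
\end{prop}

Stein manifolds admit complete K\"ahler metrics. So does $Z\setminus\Sigma$, if $Z$ is a reduced Stein space and $\Sigma\supset\mathrm{sing}(Z)$ is the zero set of finitely many bounded holomorphic functions $h_j$. Indeed, one adds $-i\partial\db\log(-\log\epsilon\sum|h_j|^2)$ to the Levi form of a suitable exhaustion.

\begin{prop}[{\cite[Th.~1.1]{DNWZ}}]\label{converse}
Let $V$ be a holomorphic bundle with a smooth Hermitian metric on a ball $B\subset\C^d$. Suppose that, for every smooth strictly plurisubharmonic $\psi$ and every smooth, compactly supported, $\db$-closed $V$-valued $(d,1)$-form $f$, there is a solution of $\db v=f$ with
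$$\int_B|v|^2e^{-\psi}\leq\int_B|f|^2_{i\partial\db\psi}\,e^{-\psi}.$$
Then $V$ is Nakano semipositive.
\end{prop}

\begin{prop}[\cite{OT}]\label{ot}
Let $s$ be a holomorphic function on a Stein manifold $\Omega$ of dimension $m+1$, with $|s|\leq2$ and $ds\neq0$ on $Y=\{s=0\}$. For every holomorphic $L^2$ $m$-form $v$ on $Y$ there is a holomorphic $(m+1)$-form $u$ on $\Omega$ with $u=ds\wedge v$ along $Y$ and $\int_\Omega|u|^2\leq C\int_Y|v|^2$. The constant $C$ does not depend on $\Omega$, $s$ or $v$.
\end{prop}

We also use standard facts on coherent sheaves \cite{GR}: Grauert's direct image theorem, Cartan's Theorem B, and the Fr\'echet topology on sections. In this topology the sections of a coherent subsheaf form a closed subspace, and bounded sets are relatively compact. For the proper direct image of a vector bundle, it is the topology of locally uniform convergence upstairs. Compact sets lift through surjections of Fr\'echet spaces. Hence, over a Stein open set, bounded sequences of sections lift to bounded sequences through surjections of coherent sheaves.

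\subsection{Functional analytic tools}

\begin{lemma}\label{unitary}
Let $H_t$, $t\neq0$, and $H$ be separable Hilbert spaces of infinite dimension. Suppose we are given a collection of families $\eta_t\in H_t$, each with an assigned vector $\eta\in H$. Assume that the vectors $\eta$ span a dense subspace, and that $\langle\eta_t,\eta_t'\rangle\to\langle\eta,\eta'\rangle$ as $t\to0$ for any two of the families. Then there are unitary maps $J_t:H_t\to H$ with $J_t\eta_t\to\eta$ for all these families.
\end{lemma}

\begin{proof}
Choose an orthonormal basis $e_j$ of $H$ in the span of the $\eta$, and corresponding linear combinations $e_{j,t}$ of the families. Orthonormalize $e_{1,t},\dots,e_{n(t),t}$, where $n(t)\to\infty$ slowly enough, and complete the result to an orthonormal basis of $H_t$. Let $J_t$ send this basis to $(e_j)$. Then each coefficient of $J_t\eta_t$ converges to that of $\eta$, and so does the norm.
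\end{proof}

We write $x_t\to x$ if $J_tx_t\to x$ strongly, and $x_t\wto x$ if $J_tx_t\to x$ weakly. We use the same notation along sequences $t\to0$. Thus $x_t\wto x$ if and only if $x_t$ is bounded and $\langle x_t,\eta_t\rangle\to\langle x,\eta\rangle$ for the given families. These are the notions of convergence of \cite{KS}. If $x_t\wto x$ and $y_t\wto y$, then
\begin{equation}\label{defect}
\limsup|\langle x_t,y_t\rangle-\langle x,y\rangle|\leq\bigl(\limsup\|x_t\|^2-\|x\|^2\bigr)^{1/2}\sup\|y_t\|.
\end{equation}

\begin{prop}[{\cite[Lemma 2.8]{KS}}]\label{ks}
Let $B_n$ and $B$ be bounded operators on a separable Hilbert space. If $B_nx_n\to Bx$ strongly whenever $x_n\to x$ weakly, then $B$ is compact and $\|B_n-B\|\to0$.
\end{prop}

\subsection{Semistable models and residues}

We shrink $\mathbb D$ whenever convenient. By the semistable reduction theorem \cite{KKMS}, after a base change $t=s^e$ there are a manifold $M$ and a proper modification $\pi:M\to\X$ with two properties. It is an isomorphism outside $X_0$, and the divisor $E$ of $p\circ\pi$ is reduced with simple normal crossings. If $p$ is projective, $\pi$ can be chosen projective.

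We give the new total space the metric $\gamma+|ds|^2$. The base change then alters neither the Hermitian manifolds $X_t$ nor the space $X_0$. So we assume $e=1$, and we write $p$ also for $p\circ\pi$. The form $\pi^*\gamma$ is smooth and semipositive on $M$.

A \emph{stratum of depth $k$} is a connected component $S$ of an intersection of $k+1$ distinct components of $E$. It is a compact manifold of dimension $m-k$. Let $W_k\subset K_M$ be the subsheaf of sections which vanish on all strata of depth $k+1$. Then
$$pK_M=W_{-1}\subset W_0\subset\dots\subset W_m=K_M.$$
Take coordinates $(z_0,\dots,z_l,w)$ with $p=z_0\cdots z_l$. If $l\leq k$ then $W_k=K_M$. If $l\geq k$ then $W_k$ is generated by the forms $z_J\,dz\wedge dw$, where $z_J=\prod_{j\in J}z_j$ and $|J|=l-k$.

Fix an order on the components of $E$. For $u\in W_k$ and $S$ of depth $k$, let $\Res_Su$ be the iterated Poincar\'e residue of $u/p$ along $S$. The local generators show that it is a holomorphic section of $K_S$. All these residues vanish exactly when $u\in W_{k-1}$. We obtain coherent sheaves
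$$\W_k:=\pi_*W_k,\qquad \G_k:=\W_k/\W_{k-1}\ \subset\ \PP_k:=\bigoplus_{S\text{ of depth }k}\pi_*K_S\qquad(0\leq k\leq m).$$
For a section $u$ of $K_M$, let $u_t$ be the $m$-form on $X_t$ such that $u=dp\wedge u_t$. Put
$$\ell=\ell(t):=2\pi\log|t|^{-2}.$$

We will often use the following remark. Suppose that $|a_t|^2$ and $|b_t|^2$ are bounded by measures which are supported in a fixed compact subset of $M$ and converge weakly to mutually singular measures $\mu$ and $\mu'$. Then
\begin{equation}\label{sing}
\int_{X_t}|a_t||b_t|\to0.
\end{equation}
To see this, choose a continuous $f:M\to[0,1]$ with $\int f\,d\mu$ and $\int(1-f)\,d\mu'$ small. Split the integral using $f$ and $1-f$, and apply the Cauchy-Schwarz inequality.

\begin{lemma}\label{res}
Let $O\subset M$ be open and $0\leq k\leq m$.
\begin{enumerate}
\item For $u\in W_k(O)$ we have $\ell^{-k}|u_t|^2\to\frac1{k!}\sum_S|\Res_Su|^2$ weakly as measures on $O$, where $S$ runs over the strata of depth $k$. The mass of $\ell^{-k}|u_t|^2$ on a compact set is bounded, uniformly for $u$ in a bounded subset of $W_k(O)$.
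\item Let $u^n$ be a bounded sequence in $W_k(O)$ and let $t_n\to0$. Suppose that $(u^n)_{t_n}$ is bounded in $L^2$ on each compact subset of $O$. Then $\ell(t_n)^{k/2}\Res_Su^n$ is locally uniformly bounded on $S\cap O$, for each $S$ of depth $k$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\nu_t=|dz_1/z_1\wedge\dots\wedge dz_k/z_k|^2$ on $\{z_0\cdots z_k=t\}\subset\C^{k+1}$. In logarithmic polar coordinates one finds, when $|t|<\rho^{k+1}$,
\begin{equation}\label{vol}
\nu_t\{|z_i|<\rho\text{ for all }i\}=\tfrac1{k!}\bigl(\ell(t)+4\pi(k+1)\log\rho\bigr)^k.
\end{equation}
Hence $\ell^{-k}\nu_t$ converges weakly to $1/k!$ times the Dirac mass at $0$.

1. We work in a polydisc with $p=z_0\cdots z_l$. Suppose $l\geq k$. By Taylor expansion $u=\sum_Ja_Jz_J\,dz\wedge dw$, and on smaller polydiscs the $a_J$ are bounded in terms of $u$. On $X_t$, the measure of the $J$-th term is $|a_J|^2$ times
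$$\nu_{t/z_J}\otimes\Bigl|\bigwedge_{j\in J}dz_j\wedge dw\Bigr|^2,$$
where $\nu$ refers to the $k+1$ variables $z_i$ with $i\notin J$. Formula \eqref{vol} and dominated convergence give both assertions for each term. The cross terms disappear in the limit by \eqref{sing}. If $l<k$, the case $k=l$ shows that the mass of $|u_t|^2$ is $O(\ell^l)$, so the limit is zero.

2. Near a point of $S$ which lies on no further component of $E$, write $p=z_0\cdots z_k$ and $u^n=a_n(z,w)\,dz\wedge dw$. Put $\rho_n=|t_n|^{1/(2k+2)}$. By \eqref{vol}, the set where all $|z_i|<\rho_n$ has $\nu_{t_n}$-measure $(\ell/2)^k/k!$. On this set $a_n(z,w)=a_n(0,w)+O(\rho_n)$. So the local $L^2$-norm of $a_n(0,\cdot)$ is $O(\ell^{-k/2}+\rho_n)=O(\ell^{-k/2})$. This proves the claim away from the other components. Near them, apply the maximum principle on polydiscs in $S$ whose distinguished boundaries avoid them.
\end{proof}

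\section{Degeneration of the $L^2$-$\db$-complex}

We first define a limit of the spaces $H_t^q:=L^2\Omega^{m,q}(X_t,F,\gamma)$. We then construct the limit complex inside it, and finally we prove convergence. A Hilbert space written without the index $q$ denotes the sum over all degrees.

\subsection{Convergence of forms}

The image $Z=\pi(S)$ of a stratum is an irreducible subvariety of $X_0$. We call these finitely many subvarieties \emph{supports}. For each support, fix a smooth dense Zariski open subset $Z^\circ$ over which all strata with image $Z$ are submersive. Let $S^\circ$ be the set of points of $S\cap\pi^{-1}(Z^\circ)$ which lie on no further component of $E$. Define
$$\widehat H^q:=\bigoplus_SL^2\bigl(S^\circ,\ \pi^*(\Lambda^{0,q}Z^\circ\otimes F)\otimes K_S\bigr),\qquad\|\eta\|^2=\sum_S\frac1{k!}\int_{S^\circ}|\eta|^2.$$
Here $k$ is the depth of $S$, and $Z^\circ$ carries the metric $\gamma$. Shrinking $Z^\circ$ changes neither this space nor the convergence defined below.

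Let $d=\dim Z$. An \emph{adapted chart} at a point of $S^\circ$ is a small polydisc in $M$ with coordinates $(z_0,\dots,z_k,w_1,\dots,w_{m-k})$, defined near its closure, with the following properties:
\begin{itemize}
\item $p=z_0\cdots z_k$, the $z_i$ being ordered like the components of $E$;
\item $\pi^*F$ is holomorphically trivialized;
\item $\pi^*\gamma$ is uniformly positive on $T':=\mathrm{span}(\partial/\partial w_1,\dots,\partial/\partial w_d)$.
\end{itemize}
The distribution $T'$ is tangent to the fibres $X_t$. Along $S$, the map $d\pi$ identifies it isometrically with $TZ^\circ$.

Let $\eta=b(w)\otimes dw\in\widehat H^q$ be continuous, with compact support in the part of $S^\circ$ inside the chart. We regard $b$ as a vector valued form in $d\overline w_1,\dots,d\overline w_d$, and so as a form on $T'$ over the whole chart. Let $\widetilde b$ be its extension to $TX_t$ by $\gamma$-orthogonal projection onto $T'$. Then
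\begin{equation}\label{ext}
\langle\varphi,\widetilde b\rangle=\langle\varphi|_{T'},b\rangle
\end{equation}
pointwise, for every $(0,q)$-form $\varphi$ on $X_t$. With a cut-off function $\chi(z)$ equal to $1$ near $z=0$, we define the \emph{elementary family}
$$\eta_t:=\ell^{-k/2}\chi(z)\,\widetilde b\wedge(dz\wedge dw)_t\in H_t^q.$$

\begin{lemma}\label{elem}
Any two elementary families satisfy $\langle\eta_t,\eta_t'\rangle\to\langle\eta,\eta'\rangle$.
\end{lemma}

\begin{proof}
For different strata this follows from Lemma \ref{res} and \eqref{sing}. Suppose the strata agree. The function $\langle\widetilde b,\widetilde b'\rangle$ is computed from $b$, $b'$ and the values of $\pi^*\gamma$ on frames of the two distributions. Hence it extends continuously to the intersection of the charts. On $S$ both distributions are mapped onto $TZ^\circ$, so its value there is $\langle b,b'\rangle$. Now apply the polarized form of Lemma \ref{res}(1).
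\end{proof}

Lemma \ref{unitary} now gives unitary maps $J_t:H_t^q\to\widehat H^q$, and with them the notions of strong and weak convergence. For $f\in C(\X)$ we have $\|f\eta_t-(f\eta)_t\|\to0$. Therefore multiplication by $f$ passes to the limit. Convergence \emph{locally on} an open set $U\subset\X$ will mean convergence after multiplication by any $f\in C_c(U)$.

\begin{lemma}\label{closable}
Suppose that $\alpha_t\in\mathcal D(\db)$, $\alpha_t\wto\alpha$ and $\db\alpha_t\wto\beta$. Then in every adapted chart $\beta=\db{}'\alpha$ in the sense of distributions, where $\db{}'=\sum_{j\leq d}d\overline w_j\wedge\partial/\partial\overline w_j$.
\end{lemma}

\begin{proof}
In the chart write $\alpha_t=\varphi_t\wedge(dz\wedge dw)_t$, and let $a_t(z,w)=\varphi_t|_{T'}$. Put
$$\mathrm{Av}(\alpha_t)=\ell^{-k/2}\int\chi(z)\,a_t(z,w)\,d\nu_t(z).$$
This form is bounded in $L^2(dw)$. We have $\mathrm{Av}(\db\alpha_t)=\db{}'\mathrm{Av}(\alpha_t)$, since $T'$ is spanned by coordinate fields in the $w$ variables.

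By \eqref{ext}, the product $\langle\alpha_t,\eta_t\rangle$ involves only $a_t$, $b$ and the metrics of $T'$ and $F$ at $(z,w)$. Replace these metrics by their values at $(0,w)$. By the Cauchy-Schwarz inequality the error is $o(1)$, because $\ell^{-k}\nu_t$ concentrates at $z=0$. It follows that $\mathrm{Av}(\alpha_t)\otimes dw\to\alpha/k!$ as distributions. The same holds for $\db\alpha_t$ and $\beta$, which proves the lemma.
\end{proof}

A \emph{test form} $\xi$ is a finite formal sum of terms $(\varphi,u,k)$. In each term $u\in(\W_k\otimes F)(U)$ for some open $U\subset\X$, and $\varphi$ is a smooth $(0,q)$-form with compact support in $U$. For one term put
$$\xi_t:=\ell^{-k/2}\varphi\wedge u_t\in H^q_t,\qquad \xi_0:=\bigl(\varphi|_{Z^\circ}\otimes\Res_Su\bigr)_{S\text{ of depth }k}\in\widehat H^q,$$
where $Z=\pi(S)$. Put also $\db\xi:=(\db\varphi,u,k)$, so that $\db(\xi_t)=(\db\xi)_t$.

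For $q>0$ the forms $\xi_t$ need not converge strongly, since the components of $\varphi$ normal to $Z$ are lost in the limit. The second part of the next lemma shows that forms of bounded energy do not detect these components.

\begin{lemma}\label{test}
Let $\xi$ be a test form.
\begin{enumerate}
\item We have $\xi_t\wto\xi_0$. The convergence is strong if $q=0$.
\item If $\alpha_t\wto\alpha$ and $\db^*\alpha_t$ is bounded, then $\langle\xi_t,\alpha_t\rangle\to\langle\xi_0,\alpha\rangle$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $\xi$ has one term, that $U$ is embedded in an open subset of $\C^N$ with a metric inducing $\gamma$, and that $\varphi$ is an ambient form. Let
$$\mu=\sum_Z\mu_Z,\qquad\mu_Z=\frac1{k!}\sum_{\pi(S)=Z}\pi_*|\Res_Su|^2,$$
where $S$ has depth $k$. The measure $\mu_Z$ is carried by $Z$ and vanishes on its proper analytic subsets. Restriction to a subspace does not increase the norm of a form. So by Lemma \ref{res}
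\begin{equation}\label{mu}
\limsup\|\xi_t\|\leq\|\varphi\|_{L^2(\mu)},\qquad\|\xi_0\|\leq\|\varphi\|_{L^2(\mu)},
\end{equation}
with equalities if $q=0$.

1. Pair $\xi_t$ with an elementary family. If its stratum has depth $k$, then \eqref{ext} and Lemma \ref{res} give the required limit. Otherwise the limit is zero by \eqref{sing}. For $q=0$, strong convergence follows from \eqref{mu}.

2. Keep $u$ fixed and let $\varphi$ vary. After passing to a subsequence, the limit
$$\Lambda(\varphi):=\lim\langle\xi_t,\alpha_t\rangle-\langle\xi_0,\alpha\rangle$$
exists for all $\varphi$. By \eqref{mu}, $\Lambda(\varphi)=\int\langle\varphi,g\rangle\,d\mu$ for some $g\in L^2(\mu)$. It suffices to show that $g=0$ $\mu_Z$-almost everywhere, for each $Z$.

We work near a point of $Z^\circ$ which lies only on supports containing $Z$. These points have full $\mu_Z$-measure. Near such a point $\mu_{Z'}(Z)=0$ for $Z'\neq Z$. Write $Z=\{h=0\}$, where $h=(h_j)$ is part of an ambient coordinate system. Let $\chi_\epsilon=\chi(|h|/\epsilon)$, where $0\leq\chi\leq1$ has compact support and equals $1$ near $0$. Then
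$$\Lambda(\chi_\epsilon\varphi)\to\int\langle\varphi,g\rangle\,d\mu_Z\qquad(\epsilon\to0).$$
We show that this limit is zero for two kinds of forms $\varphi$, which together span all ambient forms along $Z$.

Suppose first that $\varphi=d\overline h_j\wedge\psi$. Then
$$\chi_\epsilon\varphi=\db(\overline h_j\chi_\epsilon\psi)-\overline h_j\,\db(\chi_\epsilon\psi).$$
The forms $\overline h_j\chi_\epsilon\psi$ and $\overline h_j\db(\chi_\epsilon\psi)$ are uniformly bounded and tend to zero pointwise. Hence they tend to zero in $L^2(\mu)$. Move $\db$ onto $\alpha_t$ and use \eqref{mu}. This shows that the first term of $\Lambda(\chi_\epsilon\varphi)$ tends to zero. The second term does too, because $\varphi$ restricts to zero on $Z^\circ$.

Suppose next that, along $Z$, the form $\varphi$ is orthogonal to all forms $d\overline h_j\wedge\psi$. Then restriction to $Z^\circ$ preserves its norm. By \eqref{defect} and \eqref{mu},
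$$|\Lambda(\chi_\epsilon\varphi)|^2\leq C\sum_{Z'\neq Z}\int\chi_\epsilon^2|\varphi|^2\,d\mu_{Z'}\to0.\qedhere$$
\end{proof}

We come to the Montel theorem for the varying fibres.

\begin{prop}\label{montel}
Let $U\subset\X$ be open and let $t_n\to0$, $t_n\neq0$. Let $v_n$ be holomorphic $F$-valued $m$-forms on $U\cap X_{t_n}$ which are bounded in $L^2$ on each compact subset of $U$. After passing to a subsequence, every point of $U\cap X_0$ has a neighbourhood $U'$ with sections $u^k\in(\W_k\otimes F)(U')$ such that
$$v_n-\sum_{k=0}^m\ell(t_n)^{-k/2}(u^k)_{t_n}\to0$$
in $L^2$ on compact subsets of $U'$. In particular $v_n$ converges strongly, locally on $U$, to a section of $\bigoplus_k\G_k\otimes F$.
\end{prop}

\begin{proof}
By a diagonal argument it suffices to treat one Stein open set $U'\Subset U$, and we may take $F$ trivial there. Write $\ell_n=\ell(t_n)$.

Apply Prop.~\ref{ot} to the Stein manifold $U'\setminus X_0$ and the function $p-t_n$. Holomorphic $L^2$ forms of top degree extend across $E$. We obtain a bounded sequence $w^{m,n}\in\W_m(U')$ with $(w^{m,n})_{t_n}=v_n$.

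Suppose that $k\geq0$, that $w^{k,n}$ is bounded in $\W_k(U')$, and that $(w^{k,n})_{t_n}$ is locally bounded in $L^2$. By Lemma \ref{res}(2), the classes of $\ell_n^{k/2}w^{k,n}$ are bounded in $\PP_k(U')$. Hence they are bounded in its closed subspace $\G_k(U')$. Lift them to a bounded sequence $u^{k,n}\in\W_k(U')$, and set
$$w^{k-1,n}:=w^{k,n}-\ell_n^{-k/2}u^{k,n}\in\W_{k-1}(U').$$
This sequence is bounded. By Lemma \ref{res}(1), its restrictions to $X_{t_n}$ are locally bounded in $L^2$. So the construction continues down to $w^{-1,n}$, which is $p$ times a bounded sequence in $\W_m(U')$. Its restriction has local norm $O(|t_n|\ell_n^{m/2})$, which tends to zero.

Now pass to a subsequence along which $u^{k,n}\to u^k$ for every $k$. Lemma \ref{res}(1), applied to $u^{k,n}-u^k$, gives the first assertion. The second follows from Lemma \ref{test}(1).
\end{proof}

\subsection{The limit complex}

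The bundle $F$ plays no role until Def.~\ref{limit}, and we take it trivial.

\begin{lemma}\label{division}
Let $h$ be a germ of holomorphic function on $\X$, and let $s$ be a germ of $\PP_k$ with $hs\in\G_k$. Let $s'$ be obtained from $s$ by setting it equal to zero on the local components of the strata where $h\circ\pi$ vanishes identically. Then $s'\in\G_k$.
\end{lemma}

\begin{proof}
Let $U$ be the trace on $\X$ of a small ball in a local embedding, with ambient coordinates $\zeta$. We may assume that, near $\overline U$, we have $|h|\leq1/2$ and $hs$ is the class of some $u\in\W_k$. Let $\chi_\epsilon=\chi(|h|/\epsilon)$, where now $\chi=0$ on $[0,1/2]$ and $\chi=1$ on $[1,\infty)$. By Lemma \ref{test}, the forms
$$\xi_t=\ell^{-k/2}\chi_\epsilon h^{-1}u_t$$
converge strongly to $\chi_\epsilon s$, locally on $U$.

The weight
$$\psi=|\zeta|^2+\frac{\log(|h|^2+\epsilon^2)}{|\log\epsilon|}$$
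is bounded independently of $\epsilon$, and $|\db\chi_\epsilon|^2_{i\partial\db\psi}\leq C|\log\epsilon|$. Apply Prop.~\ref{horm} on $U\cap X_t$ with $\omega=i\partial\db\psi$. It gives $\beta_t$ with $\db\beta_t=\db\xi_t$, and by Lemma \ref{res}(1)
$$\limsup_{t\to0}\|\beta_t\|^2\leq C|\log\epsilon|\int_{\pi^{-1}(\overline U)\cap\{\epsilon/2\leq|h|\leq\epsilon\}}|s|^2=:\delta(\epsilon).$$
On a compact subset of a complex manifold, the set $\{0<|h|\leq\epsilon\}$ has volume $O(\epsilon^c)$ for some $c>0$. Hence $\delta(\epsilon)\to0$.

The forms $\xi_t-\beta_t$ are holomorphic. By Prop.~\ref{montel} they converge along a sequence to a section of $\bigoplus_j\G_j$ over $U$. Its component $g_\epsilon\in\G_k(U)$ satisfies $\|g_\epsilon-\chi_\epsilon s\|^2\leq\delta(\epsilon)$. Thus $g_\epsilon\to s'$ in $L^2$, and so locally uniformly. Since $\G_k(U)$ is closed, it contains $s'$.
\end{proof}

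For a support $Z$, let $\PP_{k,Z}$ be the sum of the sheaves $\pi_*K_S$ over the strata of depth $k$ with image $Z$. Put $\G_{k,Z}=\G_k\cap\PP_{k,Z}$. Shrink $Z^\circ$ so that, for all $k$, the sheaves $\PP_{k,Z}/\G_{k,Z}$ and $R^j\pi_*K_S$ (for $\pi(S)=Z$ and all $j$) are locally free on it.

Over $Z^\circ$, the sheaf $\PP_{k,Z}$ is then $K_{Z^\circ}$ tensored with the bundle of holomorphic forms of top degree on the fibres of these strata. Hence
$$\G_{k,Z}|_{Z^\circ}=K_{Z^\circ}\otimes V_{k,Z}$$
for a subbundle $V_{k,Z}$ of this Hodge bundle. We give $V_{k,Z}$ the smooth metric defined by integration along the fibres, divided by $k!$.

\begin{prop}\label{structure}
The following properties hold.
\begin{enumerate}
\item $\G_k=\bigoplus_Z\G_{k,Z}$.
\item For $U\subset\X$ open, every holomorphic $L^2$ section of $K_{Z^\circ}\otimes V_{k,Z}$ on $U\cap Z^\circ$ extends to a section of $\G_{k,Z}$ on $U$.
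\item $V_{k,Z}$ is Nakano semipositive.
\end{enumerate}
\end{prop}

\begin{proof}
1. Let $s=\sum s_{Z'}$ be a germ of $\G_k$, with $s_{Z'}\in\PP_{k,Z'}$, and fix $Z$. By prime avoidance there is a germ $h$ which vanishes on $Z$, but on no local branch of any support $Z'\not\subset Z$. Lemma \ref{division} gives $\sum_{Z'\not\subset Z}s_{Z'}\in\G_k$. Hence $\sum_{Z'\subset Z}s_{Z'}\in\G_k$. Induction on $\dim Z$ shows that $s_Z\in\G_k$.

2. Such a section consists of holomorphic $L^2$ forms of top degree on the strata, defined outside proper analytic subsets. It therefore extends to $s\in\PP_{k,Z}(U)$. The class of $s$ modulo $\G_{k,Z}$ is supported in $Z\setminus Z^\circ$. By the Nullstellensatz, locally $hs\in\G_{k,Z}$ for some $h$ which vanishes on no branch of $Z$. Lemma \ref{division} gives $s\in\G_{k,Z}$.

3. Near a point of $Z^\circ$ take ambient coordinates $\zeta=(w,h)$ with $Z=\{h=0\}$. Let $U=\X\cap(B\times B')$, where $B$ and $B'$ are small balls. Lift a frame $s_j$ of $\G_{k,Z}$ to sections $u^j$ of $\W_k$ near $\overline U$.

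Let $\psi$ and $f=\sum f_j\wedge s_j$ be as in Prop.~\ref{converse}. Write $f_j=\db g_j$, with $g_j$ smooth on $B$, and regard all these objects as defined on $U$ through $w$. The form
$$f_t=\ell^{-k/2}\sum f_j\wedge u^j_t$$
is $\db$-closed on $U\cap X_t$. Apply Prop.~\ref{horm} with the weight $\psi+|t||\zeta|^2$ and with its Levi form as metric. This metric dominates the pull-back of $i\partial\db\psi$. We obtain $v_t$ with $\db v_t=f_t$ and
$$\int|v_t|^2e^{-\psi}\leq(1+o(1))\,\ell^{-k}\int_{U\cap X_t}\sum_{j,l}\langle f_j,f_l\rangle_{i\partial\db\psi}\,e^{-\psi}\,i^{m^2}u_t^j\wedge\overline{u_t^l},$$
where the inner products are computed on $B$. The residues of the $u^j$ live only on strata over $Z$. So by Lemma \ref{res} the right side tends to $\int_B|f|^2_{i\partial\db\psi}e^{-\psi}$.

The forms $v_t-\ell^{-k/2}\sum g_ju^j_t$ are holomorphic. By Prop.~\ref{montel}, $v_t$ converges locally along a sequence. The $(k,Z)$-component $v$ of the limit is $\sum g_js_j$ plus a section of $\G_{k,Z}$. Thus $\db v=f$, and $v$ satisfies the estimate required in Prop.~\ref{converse}.
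\end{proof}

\begin{defi}\label{limit}
The \emph{limit complex} is
$$H_0^q:=\bigoplus_{k,Z}L^2\Omega^{\dim Z,q}(Z^\circ,V_{k,Z}\otimes F,\gamma),$$
with the maximal extension of $\db$ on each summand. We denote its rolled-up operator $\db+\db^*$ by $\Dd_0$.
\end{defi}

By Fubini's theorem, $H_0$ is a closed subspace of $\widehat H$. Let $P_0$ be the orthogonal projection onto it. By Prop.~\ref{structure}(1), every test form satisfies $\xi_0\in\mathcal D(\db)\subset H_0$ and $\db(\xi_0)=(\db\xi)_0$.

\subsection{From compact convergence to convergence of the spectrum}

Fix finitely many local embeddings whose domains cover $X_0$ and on which $F$ is trivial. Multiply a partition of unity subordinate to them by lattice partitions of unity in the ambient spaces, of mesh comparable to $r$. For each small $r$ this gives a finite cover $\{U_a\}$ of a fixed neighbourhood of $X_0$, and smooth functions $\chi_a$ with compact support in $U_a$, such that:
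\begin{itemize}
\item each $U_a$ is the trace of a ball of radius $r$ in one of the embeddings;
\item no point lies in more than $C$ of the sets $U_a$;
\item $\sum\chi_a=1$ on that neighbourhood, $0\leq\chi_a\leq1$, and $|d\chi_a|\leq C/r$.
\end{itemize}
In this subsection $C$ is independent of $r$ and $t$. For $A=(a_0,\dots,a_j)$ put
$$U_A=U_{a_0}\cap\dots\cap U_{a_j},\qquad\varphi_A=\chi_{a_0}\,\db\chi_{a_1}\wedge\dots\wedge\db\chi_{a_j}.$$
The set $U_A$ is Stein, and $\varphi_A$ has compact support in it.

For a \v Cech $j$-cochain $c=(c_A)$ of forms, let $\Theta c=\sum_A\varphi_A\wedge c_A$. Let $\delta$ be the \v Cech differential. From $\sum\chi_a=1$ and $\sum\db\chi_a=0$ we get
\begin{equation}\label{theta}
\db\,\Theta c=\Theta\delta c+(-1)^j\Theta\db c.
\end{equation}

\begin{lemma}\label{homotopy}
For all small $r$ and $t$, including $t=0$, there are operators $K_r$ and $T_r$ on $H_t$, of degrees $0$ and $-1$, which preserve $\mathcal D(\db)$ and satisfy
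\begin{equation}\label{hom}
\alpha=K_r\alpha+\db T_r\alpha+T_r\db\alpha\quad(\alpha\in\mathcal D(\db)),\qquad\|K_r\|\leq C,\qquad\|T_r\|\leq Cr.
\end{equation}
Moreover $K_r\alpha=\sum_A\varphi_A\wedge c_A$, where each $c_A$ is holomorphic over $U_A$ and has $L^2$-norm at most $C\|\alpha\|$.
\end{lemma}

\begin{proof}
Consider the maximal complex on $U_A\cap X_t$, or on the sets $U_A\cap Z^\circ$ if $t=0$. Apply Prop.~\ref{horm} with the Euclidean metric of the embedding containing $U_{a_0}$ and the trivial metric on $F$. Use the weight $|\zeta-\zeta_0|^2/r^2$, where $\zeta_0$ is the centre of the ball. For $t=0$ this is allowed by Prop.~\ref{structure}(3). The weight lies between $0$ and $1$, and the metrics are uniformly equivalent to the given ones.

Hence the local complex is exact in positive degrees, and its Green operator $G$ has norm at most $Cr$. We set $G=0$ in degree zero. On the local domain
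$$\db G+G\db=1-P,$$
where $P$ is the orthogonal projection onto the holomorphic sections in degree zero.

Let $G$ and $P$ act on cochains componentwise. Put $R_0\alpha=(\alpha|_{U_a})$ and $R_{j+1}=\delta GR_j$. Then $\delta R_j=0$ and $\|R_j\|\leq Cr^j$, while $\Theta$ has norm at most $Cr^{-j}$ on $j$-cochains.

Let $\alpha\in\mathcal D(\db)$ have degree $q$. Induction gives $\db R_j\alpha=(-1)^jR_j\db\alpha$ for $j\leq q$. Together with \eqref{theta} this yields
\begin{align*}
\db\,\Theta GR_j\alpha+\Theta GR_j\db\alpha&=(-1)^j\Theta R_j\alpha+\Theta R_{j+1}\alpha\qquad(j<q),\\
\Theta GR_q\db\alpha&=(-1)^q\bigl(\Theta R_q\alpha-\Theta PR_q\alpha\bigr).
\end{align*}
Let $\epsilon_j=(-1)^{j(j+1)/2}$. Define $T_r=\sum_j(-1)^j\epsilon_j\Theta GR_j$, and $K_r=\epsilon_q\Theta PR_q$ in degree $q$. Since $\Theta R_0\alpha=\alpha$, the identities above telescope to \eqref{hom}. The bounds follow from those for $G$, $R_j$ and $\Theta$.
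\end{proof}

Note that \eqref{hom} implies $\db K_r=K_r\db$ on $\mathcal D(\db)$.

\begin{lemma}\label{core}
The forms $\xi_0$, with $\xi$ a test form, are a core for $\db$ on $H_0$. Moreover $\Theta$ induces an isomorphism from $\bigoplus_kH^q(X_0,\G_k\otimes F)$ onto the $q$-th cohomology group of the limit complex.
\end{lemma}

\begin{proof}
Let $\alpha\in\mathcal D(\db)\subset H_0$. By Prop.~\ref{structure}(2), each $c_A$ in Lemma \ref{homotopy} is a section of $\bigoplus\G_k\otimes F$ on the Stein set $U_A$. It lifts to $\bigoplus\W_k\otimes F$. Hence $K_r\alpha=\xi_0$ for some test form $\xi$.

As $r\to0$ we have $T_r\alpha\to0$, and $\db T_r\alpha$ stays bounded by \eqref{hom}. So $\db T_r\alpha\to0$ weakly, and therefore $K_r\alpha\to\alpha$ weakly. In the same way $\db K_r\alpha=K_r\db\alpha\to\db\alpha$ weakly. A linear subspace which is weakly dense in the graph is dense in it. This proves the first assertion.

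The forms which are locally on $X_0$ in the maximal domain make up a complex of fine sheaves. By the local exactness in the proof of Lemma \ref{homotopy} and by Prop.~\ref{structure}, it is a resolution of $\bigoplus\G_k\otimes F$. The map $\Theta$ is the usual comparison map from the \v Cech complex of a Stein cover to the global sections of such a resolution.
\end{proof}

We can now prove the main result.

\begin{teo}\label{main}
Let $p:(\X,\gamma)\to\mathbb D$ be any degeneration, and let $F\to\X$ be any Hermitian holomorphic vector bundle. Then $\Dd_0$ has discrete spectrum, and
$$\lim_{t\to0}\bigl\|J_t(\Dd_t+i)^{-1}J_t^{-1}-(\Dd_0+i)^{-1}P_0\bigr\|=0.$$
Consequently $\lambda_j^q(t)\to\lambda_j^q(0)$ for all $j$ and $q$. The kernel of $\Dd_0$ in degree $q$ is isomorphic to $\bigoplus_kH^q(X_0,\G_k\otimes F)$.
\end{teo}

\begin{proof}
Let $f_t\wto f\in\widehat H$ along a sequence $t\to0$, and put $\alpha_t=(\Dd_t+i)^{-1}f_t$. By Prop.~\ref{ks}, the first two assertions follow if $\alpha_t\to(\Dd_0+i)^{-1}P_0f$ strongly. Since the proposed limit is fixed, it is enough to prove this along a subsequence. The forms $\alpha_t$, $\db\alpha_t$ and $\db^*\alpha_t$ are bounded, so we may assume
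$$\alpha_t\wto\alpha,\qquad\db\alpha_t\wto\beta,\qquad\db^*\alpha_t\wto\beta'.$$
We let $r$ run through a sequence tending to zero, and we take diagonal subsequences in $t$.

\emph{Step 1: approximation by test forms.} Fix $r$. Apply Prop.~\ref{montel} to the holomorphic forms $c_A$ in $K_r\alpha_t=\sum\varphi_A\wedge c_A$. Split each $\varphi_A$ by a partition of unity subordinate to the neighbourhoods given there. We obtain a test form $\xi^r$ such that
\begin{equation}\label{approx}
\|K_r\alpha_t-\xi^r_t\|\to0,\qquad\|K_r\db\alpha_t-\db\xi^r_t\|\to0\qquad(t\to0).
\end{equation}
The second relation holds because $K_r\db=\db K_r$ and $\db$ acts only on the smooth coefficients.

\emph{Step 2: $\alpha\in\mathcal D(\db)\subset H_0$ and $\db\alpha=\beta$.} Let $x^r$ and $y^r$ be the weak limits of $T_r\alpha_t$ and $\db T_r\alpha_t$. By \eqref{hom}, $\|x^r\|=O(r)$ and $\|y^r\|=O(1)$. By Lemma \ref{closable}, $y^r=\db{}'x^r$ in all adapted charts. Hence $y^r\to0$ weakly in $\widehat H$ as $r\to0$.

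From \eqref{hom}, \eqref{approx} and Lemma \ref{test}(1) we get $\alpha=\xi_0^r+y^r+O(r)$. Thus $\xi_0^r\to\alpha$ weakly. The same argument applied to $\db\alpha_t$ shows that $\db\xi^r_0\to\beta$ weakly. The graph of $\db$ on $H_0$ is weakly closed, and the claim follows.

\emph{Step 3: $\alpha_t\to\alpha$ strongly.} By \eqref{hom},
$$\|\alpha_t\|^2=\langle K_r\alpha_t,\alpha_t\rangle+\langle T_r\alpha_t,\db^*\alpha_t\rangle+\langle T_r\db\alpha_t,\alpha_t\rangle.$$
The last two terms are $O(r)$, uniformly in $t$. By \eqref{approx} and Lemma \ref{test}(2), the first tends to $\langle\xi_0^r,\alpha\rangle$. Letting $r\to0$, we find $\limsup\|\alpha_t\|^2\leq\|\alpha\|^2$.

\emph{Step 4: $\alpha\in\mathcal D(\db^*)$ and $\db^*\alpha=P_0\beta'$.} For every test form $\xi$ we have
$$\langle\db\xi_t,\alpha_t\rangle=\langle\xi_t,\db^*\alpha_t\rangle.$$
Lemma \ref{test}(2) applies to both sides, since $\db^*\db^*\alpha_t=0$. It gives $\langle\db\xi_0,\alpha\rangle=\langle\xi_0,\beta'\rangle$. The claim follows because the forms $\xi_0$ are a core.

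Steps 2 and 4 give $(\Dd_0+i)\alpha=P_0(\beta+\beta'+i\alpha)=P_0f$. With Step 3, this proves the required convergence.

It follows that the positive compact operators $J_t(1+\Dd_t^2)^{-1}J_t^{-1}$ converge in norm to $(1+\Dd_0^2)^{-1}P_0$ in each degree. The space $H_0^q$ has infinite dimension for $0\leq q\leq m$. Indeed, $\pi$ is finite over the general point of a component $Z$ of $X_0$, so $V_{0,Z}\neq0$. The min-max principle now gives the convergence of the eigenvalues. The description of the kernel follows from Lemma \ref{core}.
\end{proof}

In particular, the spectrum of $\Dd_0$ does not depend on the semistable model.

\begin{cor}\label{cases}
In the setting of Th.~\ref{main} the following hold.
\begin{enumerate}
\item Suppose that $\X$ is smooth and that $X_0$ is a reduced divisor with simple normal crossings. Then the spectrum in bidegree $(m,q)$ converges to the union, over all strata $S$ of $X_0$, of the spectra of $(S,\gamma,F)$ in bidegree $(\dim S,q)$.
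\item Suppose that the fibre $X_0$ is reduced and has rational singularities. Then $\Dd_0$ is the operator $\Dd_{F,m,\mathrm{abs}}$ of the maximal complex $L^2\Omega^{m,\bullet}(\mathrm{reg}(X_0),F,\gamma)$.
\item Suppose that $m=2$ and that $\gamma$ is K\"ahler on the fibres. Then every eigenvalue of the Hodge-de Rham Laplacian of $X_t$, in every degree, has a finite limit as $t\to0$.
\end{enumerate}
\end{cor}

\begin{proof}
1. Take $\pi=\mathrm{Id}$. Then $\G_k=\bigoplus K_S$, the sum over the strata of depth $k$.

2. We may assume that $X_0$ is connected. Let $S$ be its strict transform. The sheaves $\G_{0,X_0}$ and $\pi_*K_S$ agree at a general point, so they are equal by Lemma \ref{division}.

The space $\X$ is normal and Cohen-Macaulay along $X_0$. So $\W_m\subset\omega_\X$ and $\omega_\X/p\omega_\X=\omega_{X_0}$. The composite
$$\pi_*K_S=\G_{0,X_0}\hookrightarrow\W_m/p\W_m\to\omega_{X_0}$$
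is the trace map, which is bijective by rationality. Nakayama's lemma gives $\W_m=\omega_\X$, and then $\G_{0,X_0}=\W_m/p\W_m$. Hence all the other sheaves $\G_{k,Z}$ vanish.

Finally, the maximal domain on $\mathrm{reg}(X_0)$ is contained in that on $X_0^\circ$ and contains the core of Lemma \ref{core}. So the two domains agree.

3. Take $F$ trivial. Serre duality and conjugation reduce every bidegree except $(1,1)$ to some $(2,q)$. The nonzero spectrum in bidegree $(1,1)$ is the union of the nonzero spectra in bidegrees $(1,0)$ and $(1,2)$. The Hodge numbers of $X_t$ are constant for $t\neq0$.
\end{proof}

\section{Small eigenvalues and limit $K$-homology classes}

By Th.~\ref{main}, the number of nonzero eigenvalues in bidegree $(m,q)$ which tend to zero is
$$\sum_k\dim H^q(X_0,\G_k\otimes F)-\dim H^q(X_t,K_{X_t}\otimes F).$$
We now find their asymptotic behaviour.

\begin{teo}\label{small}
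In the setting of Th.~\ref{main}, let $e$ be the order of a base change which admits a semistable model. Each eigenvalue $\lambda_j^q(t)$ either vanishes for all small $t\neq0$, or satisfies
$$\lambda_j^q(t)=(c+o(1))\,|t|^{2a}\,\bigl|\log|t|\bigr|^b\qquad(t\to0),$$
with $c>0$, $a\in\frac1e\mathbb Z_{\geq0}$, $b\in\mathbb Z$ and $|b|\leq m$.
\end{teo}

As before we may assume $e=1$. The exponents come from the following algebraic normal form. Fix one of the covers $\{U_a\}$ of \S2.3. Let $C_k$ be the direct limit, as $\epsilon\to0$, of the alternating \v Cech complexes of $\W_k\otimes F$ for the Stein covers $\{U_a\cap\{|p|<\epsilon\}\}$. It is a complex of $\C\{t\}$-modules, and its cohomology is finitely generated by Grauert's theorem. For $0\leq k\leq m$, the quotient $C_k/C_{k-1}$ computes $H^\bullet(X_0,\G_k\otimes F)$.

\begin{lemma}\label{normal}
There is a finite set $\mathcal B$ of cochains $x\in C_{k(x)}$, with $0\leq k(x)\leq m$, which has the following properties.
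\begin{enumerate}
\item The elements with $k(x)=k$ are cocycles modulo $C_{k-1}$, and their classes form a basis of $H^\bullet(X_0,\G_k\otimes F)$.
\item Some of the elements are grouped in disjoint pairs $(x,y)$ with $\delta x=t^ay$. In each pair either $a\geq1$, or $a=0$ and $k(y)<k(x)$. All elements other than these $x$ are cocycles.
\item For $-1\leq j\leq m$, consider the free $\C\{t\}$-complex on the elements $x$ with $k(x)\leq j$ and the elements $tx$ with $k(x)>j$. Its natural map to $C_j$ is a quasi-isomorphism.
\end{enumerate}
\end{lemma}

\begin{proof}
Multiplication by $t$ is injective on $C_m$, and $C_{-1}=tC_m$. Extend the filtration to all $k\in\mathbb Z$, inside $C_m[t^{-1}]$, by $C_{k-m-1}=tC_k$. Let $\tau$ be a variable of degree one, and put $\sigma=t\tau^{-m-1}$. Then $\mathcal R=\bigoplus_kC_k\tau^k$ is a complex of graded modules over $R=\C\{t\}[\tau,\sigma^{\pm1}]$, with finitely generated cohomology.

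Every nonzero homogeneous element of $R$ is a unit times a power of $\tau$. By the Smith normal form, the cohomology of $\mathcal R$ is a finite sum of shifted copies of $R$ and of $R/\tau^j$, $j\geq1$. Choose a homogeneous cocycle $\widetilde y$ generating each summand. For each summand $R/\tau^j$, choose also a homogeneous $\widetilde x$ with $\delta\widetilde x=\tau^j\widetilde y$.

The free complex $\mathcal L$ on these elements maps quasi-isomorphically to $\mathcal R$. Since $\tau$ is injective on both complexes, $\mathcal L/\tau\to\mathcal R/\tau$ is a quasi-isomorphism too. The differential of $\mathcal L/\tau$ is zero.

Multiply each generator by a power of $\sigma$, so that it has the form $x\tau^{k(x)}$ with $0\leq k(x)\leq m$. The relations become $\delta x=t^ay$, where $a(m+1)+k(x)-k(y)=j\geq1$. This gives 2. The graded pieces of the two quasi-isomorphisms give 3 and 1.
\end{proof}

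\begin{proof}[Proof of Th.~\ref{small}]
Eigenvalues with a positive limit have $a=b=0$. Choose $\lambda_*>0$ below the positive spectrum of $\Dd_0^2$, and let $\Pi_t$ be the spectral projection of $\Dd_t^2$ for $[0,\lambda_*]$. It commutes with $\db$. By Th.~\ref{main}, $J_t\Pi_tJ_t^{-1}$ converges in norm to the projection $\Pi_0$ onto the finite dimensional space $\ker\Dd_0$.

For $x\in\mathcal B$, let $\xi^x$ be the test form with terms $(\varphi_A,x_A,k(x))$, cut off outside a neighbourhood of $X_0$. Put $v_x(t)=\Pi_t\xi^x_t$. By Lemma \ref{test}(1), $v_x(t)\to\Pi_0\xi^x_0$ strongly. By Lemmas \ref{core} and \ref{normal}, these limits form a basis of $\ker\Dd_0$. So for small $t$ the $v_x(t)$ form a basis of the range of $\Pi_t$, and their Gram matrix converges to a positive definite matrix.

By \eqref{theta}, for each pair $(x,y)$ we have the exact identity
\begin{equation}\label{diag}
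\db v_x(t)=t^a\,\ell^{\,b/2}\,v_y(t),\qquad b=k(y)-k(x).
\end{equation}
All other basis vectors are $\db$-closed.

Fix a degree $q$. Order the factors $t^a\ell^{b/2}$ of the pairs with $x$ in degree $q$ by decreasing size as $t\to0$, and call them $\theta_1(t),\theta_2(t),\dots$. Let $s_1(t)\geq s_2(t)\geq\dots$ be the nonzero singular values of $\db$ on $\Pi_tH^q_t$. The product $s_1\cdots s_j$ is the norm of the $j$-th exterior power of this map.

By \eqref{diag}, the matrix of that exterior power, divided by $\theta_1\cdots\theta_j$, converges to a nonzero constant matrix. The Gram matrices converge as well. Hence $s_1\cdots s_j/|\theta_1\cdots\theta_j|$ has a positive limit for every $j$, and so does $s_j/|\theta_j|$. The nonzero eigenvalues of $\Dd_t^2$ on $\Pi_tH^q_t$ are the numbers $s_j^2$ coming from degrees $q$ and $q-1$. This proves the theorem, with the exponents $(a,b)$ given by \eqref{diag}.
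\end{proof}

\begin{cor}\label{log}
Suppose that $p$ is projective and that $F$ is trivial. Then for every nonzero eigenvalue with $\lambda_j^q(t)\to0$, the product $\lambda_j^q(t)\,|\log|t||$ has a finite positive limit.
\end{cor}

\begin{proof}
Take $\pi$ projective. We must show that every pair in Lemma \ref{normal} has $a=0$ and $k(x)-k(y)=1$.

By the Grauert-Riemenschneider theorem, $R^j\pi_*K_M=0$ for $j>0$. So $H^q(C_m)$ is the stalk at $0$ of $R^qp_*K_M$, which is torsion free by \cite{Tak}. By Lemma \ref{normal}(3), all pairs have $a=0$. By the same lemma, a pair with $k(x)-k(y)=r$ then gives a nonzero differential $d_r$ in the spectral sequence of the filtered sheaf $\W_m/\W_{-1}$. It remains to see that $d_r=0$ for $r\geq2$.

We use mixed Hodge modules, written as right $D$-modules, and two facts from \cite{Sa1} and \cite{Sa2}. First, on modules whose Hodge filtration has $F_{-1}=0$, the functor $F_0$ is exact and commutes with projective direct images. Second, the weight filtration of $\mathcal H^0\pi_*\mathcal N$ is given by the images of the modules $\mathcal H^0\pi_*W_j\mathcal N$.

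Let $\mathcal N$ be the dual of $\mathbb Q^H_E[m]$. It has $F_{-1}=0$ and $F_0=\omega_E=K_M/pK_M$. Up to a shift, its weight filtration induces on $\omega_E$ the residue filtration $W_k/W_{-1}$. Since $R^1\pi_*K_M=0$, we have $\pi_*(W_k/W_{-1})=\W_k/\W_{-1}$. Hence our filtered sheaf is $F_0$ of $\mathcal H^0\pi_*\mathcal N$ with its weight filtration. Our spectral sequence is therefore $F_0$ of the weight spectral sequence of a mixed Hodge module on the projective variety $X_0$. For $r\geq2$, the differentials of the latter join pure Hodge structures of different weights, so they vanish.
\end{proof}

We turn to $K$-homology. Smooth functions on $\X$ preserve the domain of $\Dd_0$ and have bounded commutators with it. By Th.~\ref{main}, its resolvent is compact. With the grading by the parity of $q$, it is thus an even unbounded Fredholm module, and it defines a class $[\Dd_0]\in KK_0(C(X_0),\C)$, see \cite{BJ}. Since the pair $(\X,X_0)$ can be triangulated, $X_0$ is a retract of one of its neighbourhoods.

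\begin{teo}\label{khom}
In the setting of Th.~\ref{main} the following hold.
\begin{enumerate}
\item If $\varrho$ is a retraction of a neighbourhood of $X_0$ onto $X_0$, then for small $t\neq0$
$$[\Dd_0]=\varrho_*[\Dd_t]\quad\text{in }KK_0(C(X_0),\C).$$
\item Suppose that $\X\subset\mathbb P^N\times\mathbb D$. Let $\mathcal S$ be a coherent sheaf on $\X$, flat over $\mathbb D$, with $\mathcal S|_{X_t}\cong K_{X_t}\otimes F$ for $t\neq0$. Then $[\Dd_0]$ is the Baum-Fulton-MacPherson class of $\mathcal S/p\mathcal S$. In particular, if the fibre $X_0$ is Cohen-Macaulay, it is the class of $\omega_{X_0}\otimes F$.
\end{enumerate}
\end{teo}

\begin{proof}
1. Let $I$ be a short segment starting at $0$. Over $I\setminus\{0\}$ the manifolds $X_t$ form a smooth fibre bundle, and the resolvents $B_t=(\Dd_t+i)^{-1}$ form a norm continuous family of compact operators. Let $\mathcal E$ be the space of sections $x_t\in H_t$, $t\in I$, which are continuous for $t\neq0$ and converge strongly to $x_0\in H_0$. The elementary families are continuous in $t$. Hence $\mathcal E$ is a countably generated Hilbert $C(I)$-module with fibres $H_t$. The algebra $C(p^{-1}(I))$ acts on it by multiplication.

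By Th.~\ref{main}, $B=(B_t)$ and its adjoint preserve $\mathcal E$. We check that $B$ is a compact operator on this module. Choose $x^j\in\mathcal E$ whose values at $0$ form an orthonormal basis of $H_0$. By norm convergence,
$$\lim_{n\to\infty}\ \limsup_{t\to0}\Bigl\|B_t-\sum_{j\leq n}\langle\,\cdot\,,x^j_t\rangle B_tx^j_t\Bigr\|=0.$$
A cut-off in $t$ now gives the claim.

So $f\mapsto(f(\Dd_t))$ is a representation of $C_0(\mathbb R)$ by compact operators on $\mathcal E$. It is nondegenerate on each fibre, and hence nondegenerate. It therefore extends to bounded continuous functions. In particular it defines a self-adjoint operator $Q=(\Dd_t(1+\Dd_t^2)^{-1/2})$, with $Q^2-1$ compact.

If $g$ is a smooth function on $\X$, then $\|[\Dd_t,g]\|\leq C$ for all $t\in I$. With $\kappa=\sqrt{1+s^2}$ we have
$$[Q,g]=\frac1\pi\int_0^\infty\bigl[(\Dd+i\kappa)^{-1}+(\Dd-i\kappa)^{-1},\,g\bigr]\,ds.$$
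The integrand is compact on $\mathcal E$ and has norm $O(\kappa^{-2})$. So $[Q,g]$ is compact, and by density the same holds for continuous $g$. Letting $C(X_0)$ act through $\varrho^*$, we see that $(\mathcal E,Q)$ is a Kasparov homotopy between the two classes.

2. After shrinking $\mathbb D$, choose a finite locally free resolution $\mathcal F_\bullet$ of $\mathcal S$ on $\mathbb P^N\times\mathbb D$. By flatness it restricts, on each $\mathbb P^N\times\{t\}$, to a resolution of $\mathcal S|_{X_t}$. By definition \cite{BFM}, the class of $\mathcal S|_{X_t}$ is the Alexander dual of this complex of vector bundles, which is exact outside $X_t$.

Let $Y$ be a compact polyhedral neighbourhood of $X_0$ in $\mathbb P^N$ which retracts onto $X_0$. For small $t$ the restricted complexes form a homotopy of complexes which are exact outside $Y$. So the classes of $\mathcal S|_{X_t}$ and $\mathcal S/p\mathcal S$ agree in $KK_0(C(Y),\C)$. Since $X_t$ is smooth, the first class is $[\Dd_t]$, see \cite{BD}. Apply the retraction and part 1. For the last assertion take $\mathcal S=\omega_{\X/\mathbb D}\otimes F$.
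\end{proof}

\end{document}
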